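# Beilinson's geometric height pairing: the lift to the Picard group and the field of values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rössler and Szamuely constructed a height pairing with values in $H^2(B,\mathbb Q_\ell(1))$ for homologically trivial cycles over the function field of a smooth variety $B$. They conjectured that it lifts to $\operatorname{Pic}(B)_{\mathbb Q}$. We prove this conjecture in characteristic zero. Over an arbitrary ground field we construct a canonical pairing with values in $\operatorname{Pic}(B)\otimes\Omega$, where $\Omega$ is the field generated by the intersection numbers of André's motivated cycles. We also prove that $\Omega$ cannot be replaced by a smaller field. The main tool is a Hodge decomposition for the weight spectral sequence that needs no positivity.

## 1. Introduction

Let $X$ be smooth and projective of pure dimension $d$ over a field $K$ of characteristic $c$. Fix a prime $\ell\ne c$ and integers $p,q\geq1$ with $p+q=d+1$. Write $CH^p_{\rm hom}(X)_{\mathbb Q}$ for the kernel of the cycle map $CH^p(X)_{\mathbb Q}\to H^{2p}(X_{\bar K},\mathbb Q_\ell(p))$.

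### Previous results

Let $K=k(B)$, with $B$ a smooth variety over a field $k$.

* Beilinson [Be] defined a $\mathbb Q_\ell$-valued height pairing when $B$ is a proper curve and $k$ is algebraically closed.
* Rössler and Szamuely [RS, Thm. 1.1] extended it to a pairing
$$h_{RS}:CH^p_{\rm hom}(X)_{\mathbb Q}\times CH^q_{\rm hom}(X)_{\mathbb Q}\to H^2(B,\mathbb Q_\ell(1))$$
for any $B$, when $k$ is algebraically closed or algebraic over a finite field. Their Conjecture 1.3 says that $h_{RS}$ lifts to $\operatorname{Pic}(B)_{\mathbb Q}$. They proved it when $X$ has good reduction everywhere. They left open the construction of a cohomological pairing over other perfect fields.
* Kahn [Ka] constructed a $\operatorname{Pic}(B)_{\mathbb Q}$-valued pairing on a subgroup that contains the algebraically trivial cycles. This covers $p=1,d$. In general it is a conjecture that his subgroup contains all homologically trivial cycles. Wisson [Wi] compared $h_{RS}$ with the intersection product on a regular model, up to a cohomological error term.
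* Over $\mathbb C$, Beilinson's local indices are rational by comparison with Betti cohomology. Brosnan and Pearlstein [BP] extended the analytic biextension line bundle across the boundary. Over curves, Nakayama [Na] identified the growth of its metric with the local index.
* Bloch–Gillet–Soulé [BGS], Künnemann [Kü] and Zhang [Zh] obtain algebraic correction terms at semistable fibres, assuming standard conjectures of both Lefschetz and Hodge type.

### New results

Let $V$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $c$, with an ample class $L$. For classes $a,b$ of algebraic cycles of dimension $s\le n/2$, hard Lefschetz lets us define
$$\lambda_V(a,b)=\int_V x\cup b\in\mathbb Q_\ell,\qquad\text{where } x\in H^{2s}(V,\mathbb Q_\ell(s)),\quad L^{n-2s}x=a .$$
Let $\Omega=\Omega_{c,\ell}\subset\mathbb Q_\ell$ be the field generated by all these numbers. If $c=0$, then $\Omega=\mathbb Q$ by comparison with Betti cohomology.

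**Theorem A.** *Let $B$ be a normal integral noetherian scheme over any field of characteristic $c$, with function field $K$. There is a canonical bilinear pairing*
$$h_B:CH^p_{\rm hom}(X)_{\mathbb Q}\times CH^q_{\rm hom}(X)_{\mathbb Q}\longrightarrow \operatorname{Cl}(B)\otimes_{\mathbb Z}\Omega$$
*with the following properties.*

1. *It is symmetric and commutes with flat dominant base change between such schemes.*
2. *If $c=0$, it takes values in $\operatorname{Cl}(B)_{\mathbb Q}$ and is independent of $\ell$.*
3. *Let $B$ be a smooth variety over a perfect field, and let $\pi:\mathcal X\to B$ be a regular flat projective model of $X$. Suppose $\alpha$ has an extension $\tilde\alpha\in CH^p(\mathcal X)_{\mathbb Q}$ whose cohomology class vanishes on the geometric fibres over all points of codimension one. Then $h_B(\alpha,\beta)=\pi_*(\tilde\alpha\cdot\tilde\beta)$ for every extension $\tilde\beta$ of $\beta$.*
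4. *Whenever $h_{RS}$ is defined, $h_{RS}=\operatorname{cl}\circ h_B$.*

Thus **the Rössler–Szamuely conjecture holds in characteristic zero**, in all codimensions and for arbitrary reduction. In particular, their Betti pairing over $\mathbb C$ takes values in divisor classes, which answers the Challenge in [RS, §5]. For smooth $B$, the composite $\operatorname{cl}\circ h_B$ gives a cohomological pairing over every ground field.

The coefficient field in Theorem A is optimal.

**Theorem B.** *Let $k$ be algebraically closed of characteristic $c$. The values of Beilinson's pairing on smooth projective varieties over $k(t)$ generate the field $\Omega$. Consequently the following are equivalent:*

* *the Rössler–Szamuely conjecture holds for all $B$ and $X$ over $k$;*
* *Beilinson's pairing over $k(t)$ is always $\mathbb Q$-valued;*
* *$\Omega=\mathbb Q$.*

*For $c>0$, all three follow from the standard conjecture of Lefschetz type over $\overline{\mathbb F}_c$.*

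I do not prove that $\Omega=\mathbb Q$ when $c>0$. The preprint [Su] announces the Tate conjecture in positive characteristic in a strong form that would imply this. I have not verified that preprint and do not use it.

The local result behind Theorem A is the following. Motivated maps are defined in §2.

**Theorem C.** *Let $\kappa$ be algebraically closed, and let $\mathcal X$ be projective and strictly semistable over $\kappa[[t]]$. Let $\iota:Y^{(0)}\to\mathcal X$ be the disjoint union of the components of the special fibre. Let $\bar z$ be a codimension $p$ cycle on $\mathcal X$ that is homologically trivial on the geometric generic fibre. Then*
$$\operatorname{cl}(\bar z)+\iota_*u=0\quad\text{in }H^{2p}(\mathcal X,\mathbb Q_\ell(p))$$
*for a class $u$ obtained from $\iota^*\operatorname{cl}(\bar z)$ by a motivated map. If the strata of the special fibre satisfy the standard conjecture of Lefschetz type, then $u$ is the class of an algebraic $\mathbb Q$-cycle.*

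The last assertion does not require the standard conjecture of Hodge type.

**Conventions.** Cycles have rational coefficients. Cohomology has coefficients in $\mathbb Q_\ell$, and Tate twists are mostly omitted. We use the weak and hard Lefschetz theorems [De]. We also use the standard compatibilities of cycle classes with supports with pull-back, push-forward and intersection products.

A finite-dimensional graded vector space with an operator $L$ of degree 2 is called *Lefschetz* if $L^n$ maps degree $-n$ isomorphically onto degree $n$ for all $n\ge0$. There is then a unique operator $\Lambda$ of degree $-2$ such that $[L,\Lambda]$ is the degree operator, and the space becomes an $\mathfrak{sl}_2$-module. An element $x$ of degree $-n\le0$ is *primitive* if $L^{n+1}x=0$. In that case
$$\Lambda L^kx=k(n-k+1)L^{k-1}x. \tag{1}$$

## 2. The field $\Omega$

Spread out the data $(V,L,a,b)$ over a variety over the algebraic closure of the prime field. By smooth proper base change, $\lambda_V(a,b)$ is constant in the resulting family. Hence every generator of $\Omega$ arises over that algebraic closure, and so over every algebraically closed field of characteristic $c$. In particular, the standard conjecture of Lefschetz type over $\overline{\mathbb F}_c$ implies $\Omega=\mathbb Q$.

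Place $H^i(V)$ in degree $i-\dim V$, so that $H^*(V)$ is Lefschetz. Consider linear maps between the cohomology spaces of smooth projective schemes over a fixed algebraically closed field. Call such a map *motivated* if it is an $\Omega$-linear combination of composites of algebraic correspondences and operators $\Lambda$. This notion and the idea of the next lemma are due to André [An].

**Lemma 2.1.** *The characteristic polynomial of a motivated endomorphism has coefficients in $\Omega$. In particular, a motivated endomorphism of $H^*(\mathrm{point})$ is a scalar in $\Omega$.*

*Proof.* The operators $L$ and $\Lambda$ are self-adjoint for the Poincaré pairing, and distinct $\mathfrak{sl}_2$-isotypic components are orthogonal. Write $a_m$ for the component of $a$ of highest weight $m$. Extend $\lambda_V$ to non-algebraic classes by the same formula. For algebraic $a,b$ of degree $e\ge0$,
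$$\lambda_V(L^ia,L^ib)=\sum_{m\ge e+2i}\lambda_V(a_m,b_m).$$
Taking differences shows that each $\lambda_V(a_m,b_m)$ lies in $\Omega$.

We claim that $\int a\cup\Lambda^kb\in\Omega$ for all algebraic $a,b$. By symmetry we may assume that $b$ has degree $e\ge k$ and $a$ has degree $2k-e$. By (1), the integral is a rational combination of the numbers $\lambda_V(b_m,(L^{e-k}a)_m)$. This proves the claim.

Now polarize a product $V_1\times\dots\times V_r$ by $\sum t_iL_i$, with $t_i$ positive integers. Its operator $\Lambda$ is $\sum t_i^{-1}\Lambda_i$. Interpolation in the $t_i^{-1}$ gives
$$\int a\cup(\Lambda_1^{k_1}\otimes\dots\otimes\Lambda_r^{k_r})\,b\in\Omega\qquad\text{for algebraic }a,b.$$
The correspondence $\Lambda$ on $V$ has class $(1\otimes\Lambda)[\text{diagonal}]$. So, by the Lefschetz trace formula, the supertrace of a composite of algebraic correspondences and operators $\Lambda$ is a sum of integrals of this form.

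The Künneth projectors are motivated, since on each component they are rational polynomials in $[L,\Lambda]$. Therefore ordinary traces of motivated endomorphisms also lie in $\Omega$. Applying this to all powers proves the lemma. ∎

## 3. A Hodge decomposition without positivity

Let $\mathcal X$ be as in Theorem C, of relative dimension $d$, with special fibre $Y$ and a very ample line bundle $L$. Let $Y^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of components of $Y$. It is smooth and projective of dimension $d-m$.

Let $\rho$ and $\gamma$ be the usual alternating sums of restriction maps and of Gysin maps between the $H^*(Y^{(m)})$. They satisfy $\rho^2=\gamma^2=0$. Since $Y$ is a principal divisor, $\rho\gamma+\gamma\rho=0$ on $H^*(Y^{(m)})$ for $m\geq1$, and
$$\gamma\rho=-\iota^*\iota_*\quad\text{on }H^*(Y^{(0)}). \tag{2}$$

Put
$$E^{i,j}=\bigoplus_{m\ge|j|,\ m\equiv j\ (2)}H^{d-m+i}(Y^{(m)}),\qquad E=\bigoplus E^{i,j}.$$
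We call $i$ the $L$-degree and $j$ the $N$-degree. Write $[m,j]$ for the copy of $H^*(Y^{(m)})$ in $N$-degree $j$. Define
$$D=\rho+\gamma:[m,j]\to[m+1,j+1]\oplus[m-1,j+1],\qquad N=\mathrm{id}:[m,j]\to[m,j+2],$$
where a map to a nonexistent summand is zero. The operators $D,L,N$ commute and have bidegrees $(1,1),(2,0),(0,2)$. We have $D^2=0$, and $E$ is Lefschetz for both $L$ and $N$.

We use three known facts. Sign conventions in the references differ from ours only by signs on the summands.

* **(W1)** $(E,D)$ is the first page of the weight spectral sequence $E^{i,j}=E_1^{j,d+i-j}\Rightarrow H^{d+i}(\mathcal X_{\bar\eta})$, where $\mathcal X_{\bar\eta}$ is the geometric generic fibre [RZ], [Sa, §2]. It degenerates at the second page [It].
* **(W2)** $H(E,D)$ is Lefschetz for $N$ and for $L$. For $N$ this is the weight-monodromy theorem in equal characteristic [De], [It]. For $L$ it then follows from hard Lefschetz on $\mathcal X_{\bar\eta}$, because the abutment filtration is the monodromy filtration and $L$ commutes with monodromy.
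* **(W3)** The specialization map $\mathrm{sp}:H^*(\mathcal X)=H^*(Y)\to H^*(\mathcal X_{\bar\eta})$ is the abutment of a morphism from the Mayer–Vietoris spectral sequence $H^n(Y^{(j)})\Rightarrow H^{n+j}(Y)$ to the weight spectral sequence. On first pages this morphism is the inclusion of $\ker N=\bigoplus_j[j,j]$ in $E$ [Sa, §2].

Let $\Lambda$ and $M$ be the lowering operators of $L$ and $N$. The operator $\Lambda$ acts stratum by stratum, and $M:[m,j]\to[m,j-2]$ is multiplication by an integer. So the two $\mathfrak{sl}_2$-actions commute.

In $\operatorname{End}(E)$, the element $D$ is a highest weight vector of weight $(1,1)$. The submodule it generates is spanned by
$$D,\qquad D_1=[\Lambda,D],\qquad D_2=[M,D],\qquad D_3=[\Lambda,D_2]=[M,D_1].$$
The conjugate of $D$ by $\exp(x\Lambda+yM)$ is $D+xD_1+yD_2+xyD_3$, and it has square zero. Compare coefficients in this identity. The four operators have square zero and anticommute pairwise, except that
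$$\Delta:=DD_3+D_3D=-(D_1D_2+D_2D_1).$$
These relations show that $\Delta$ commutes with $D,D_1,D_2,D_3,\Lambda$ and $M$. Having bidegree $(0,0)$, it then commutes with $L$ and $N$ as well.

Write $E=E_{\rm nil}\oplus E_{\rm inv}$, where $\Delta$ is nilpotent on the first summand and invertible on the second. All the operators above preserve this decomposition.

**Proposition 3.1.** *$D=0$ on $E_{\rm nil}$.*

For polarized Hodge–Lefschetz modules the Laplacian $\Delta$ is classical, and the proposition follows from positivity; see [GN], [BGS]. We replace positivity by (W2) for $\mathcal X$ and its iterated hyperplane sections.

*Proof.* We use induction on $d$. For $d=0$ we have $D=0$.

*Step 1: a nilpotent ideal.* Let $\mathcal A\subset\operatorname{End}(E_{\rm nil})$ be the unital algebra generated by $L,\Lambda,N,M,D$. Let $J$ be the two-sided ideal generated by $D$.

The span $\mathcal V$ of $D,D_1,D_2,D_3$ is stable under commutators with $L,\Lambda,N,M$. Hence $J=\mathcal A\mathcal V=\mathcal V\mathcal A$. Modulo the central element $\Delta$, the four operators anticommute and have square zero. Thus $J^5=\mathcal A\mathcal V^5\subset\Delta\mathcal A$, and $J$ is nilpotent.

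*Step 2: $LD=0$ on $E_{\rm nil}$.* Choose a hyperplane section $\mathcal X'$ of $\mathcal X$ whose reduction is transversal to all strata. It is strictly semistable of relative dimension $d-1$. Denote its data by primes.

Restriction gives $r:E^{i,j}\to E'^{\,i+1,j}$, which commutes with $D,L,N,M$. The Gysin maps give $r_!:E'^{\,i,j}\to E^{i+1,j}$ with $r_!r=L$. By weak Lefschetz, $r_!$ is injective for $i\ge1$.

Let $x\in E$ be $L$-primitive of $L$-degree $-n$. Then $r_!(L^nrx)=L^{n+1}x=0$, so $L^nrx=0$. Thus $rx$ is primitive of degree $-n+1$, and is zero if $n=0$. By (1),
$$\Lambda' r=r\tilde\Lambda,\qquad\text{where }\ \tilde\Lambda L^kx:=k(n-k)L^{k-1}x\quad(0\le k\le n).$$
The operator $\tilde\Lambda$ acts by the same matrix on all irreducible $\mathfrak{sl}_2$-summands of a given dimension. By the density theorem, it lies in the algebra generated by $L$ and $\Lambda$.

It follows that $\Delta'r=r\tilde\Delta$, where $\tilde\Delta$ is given by the formula for $\Delta$ with $\Lambda$ replaced by $\tilde\Lambda$. On $E_{\rm nil}$, the operator $\tilde\Delta$ lies in $J$, so it is nilpotent. Therefore $r(E_{\rm nil})\subset E'_{\rm nil}$. By induction, $LD=r_!rD=r_!D'r=0$ on $E_{\rm nil}$.

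*Step 3: reduction to three terms.* On $E_{\rm nil}$, the operator $D$ now kills the image of $L$ and takes values in $\ker L$. Let $P$ and $Q$ be the $L$-primitive parts of $E_{\rm nil}$ of $L$-degrees $-1$ and $0$. Since $\ker L$ lies in $L$-degrees $\ge0$, the complex $E_{\rm nil}$ is the direct sum of a complex with zero differential and
$$P\xrightarrow{\ \alpha\ }Q\xrightarrow{\ L\beta\ }LP .$$
This decomposition respects both $\mathfrak{sl}_2$-actions. The maps $\alpha:P\to Q$ and $\beta:Q\to P$ commute with $N$ and raise the $N$-degree by one.

By (W2), the spaces $\ker\beta/\operatorname{im}\alpha$ and $P/\beta Q$ are Lefschetz for $N$, and $\ker\alpha\to P/\beta Q$ is bijective. So $P_0:=\beta Q$ is Lefschetz for $N$, and
$$P=\ker\alpha\oplus P_0 .$$
For $x\in P$ we have $D_3x=0$, because $\Lambda$ kills both $P$ and $Q$. Hence
$$\Delta x=D_3Dx=-\Lambda DMDx=-\beta M\alpha x. \tag{3}$$

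*Step 4: $P_0=0$.* In this step, degrees and primitivity refer to $N$. Suppose $P_0\neq0$. The operator $\Delta$ is nilpotent on $P_0$, preserves degrees and commutes with $N$. So it kills a nonzero primitive element $x\in P_0$, say of degree $-n$.

Since $N^{n+1}\alpha x=0$, the Lefschetz decomposition of $\alpha x$ has the form
$$\alpha x=u+Nv,$$
with $u$ primitive of degree $-n+1$ (zero if $n=0$) and $v$ primitive of degree $-n-1$. By (1), $M\alpha x=(n+1)v$. So (3) gives $\beta v=0$.

As $N^nu=0$, we also have
$$N^{n+1}v=\alpha N^nx. \tag{4}$$
Thus the class of $v$ in the Lefschetz space $\ker\beta/\operatorname{im}\alpha$ has degree $-n-1$ and is killed by $N^{n+1}$. This class is therefore zero, and $v=\alpha y$ for some $y\in P_0$ of degree $-n-2$.

Now $\alpha N^{n+2}y=N^{n+2}v=0$, and $\alpha$ is injective on $P_0$. Hence $N^{n+2}y=0$, so $y=0$ and $v=0$. Then (4) gives $N^nx=0$, so $x=0$. This is a contradiction.

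Therefore $P_0=0$. This means that $\beta=0$ and $P=\ker\alpha$, so $D=0$ on $E_{\rm nil}$. ∎

## 4. Proof of Theorem C

**Lemma 4.1.** *If $\xi\in H^n(\mathcal X)$ satisfies $\mathrm{sp}(\xi)=0$ and $\iota^*\xi=0$, then $\xi=0$.*

*Proof.* Suppose $\xi\ne0$. Its leading term in the Mayer–Vietoris filtration is represented by a cocycle $x\in[j,j]$ with $x\notin D(\ker N)$. Since $\iota^*\xi=0$, we have $j\ge1$. By (W1), (W3) and $\mathrm{sp}(\xi)=0$, we can write $x=Dy$ with $y\in E$ of $N$-degree $j-1$.

Then $Ny$ is a cocycle of $N$-degree $j+1$. On both $E$ and $H(E,D)$, the image of $N$ contains everything of positive $N$-degree. So $Ny=Ny'+DNy''$ for some $y',y''$ with $Dy'=0$. The element $y-y'-Dy''$ lies in $\ker N$ and has differential $x$, a contradiction. ∎

Now let $\bar z$ be as in Theorem C, and put $a=\iota^*\operatorname{cl}(\bar z)\in[0,0]$. By (W1) and (W3), $a\in DE$. By Proposition 3.1, $a\in E_{\rm inv}$.

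The operator $\Delta$ is motivated. By Lemma 2.1 and the Cayley–Hamilton theorem, there is $G\in\Omega[\Delta]$ that is inverse to $\Delta$ on $E_{\rm inv}$. Define
$$u=G^2D_3D_1a. \tag{5}$$

We have $Da=Ma=0$, hence $D_2a=0$. Therefore $\Delta a=-D_2D_1a$, and
$$\Delta^2a=DD_3\Delta a=DD_2D_3D_1a .$$
So $DD_2u=a$.

Next, $Mu=0$, because $[M,D_3D_1]=D_3^2=0$. Since $u$ has $N$-degree $0$, it lies in $[0,0]$; more precisely, $u\in H^{2p-2}(Y^{(0)})$. Hence $D_2u=MDu$ is the element $\rho u$ of $[1,-1]$. By (2),
$$a=DD_2u=\gamma\rho u=-\iota^*\iota_*u .$$
Lemma 4.1 now gives $\operatorname{cl}(\bar z)+\iota_*u=0$.

If the strata satisfy the standard conjecture of Lefschetz type, then $\Lambda$ and the Künneth projectors are algebraic. So $\Delta$ is algebraic with rational characteristic polynomial. We may then take $G\in\mathbb Q[\Delta]$, and (5) is algebraic. ∎

## 5. Construction of the pairing

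### Local indices

Let $v$ be a discrete valuation of $K$ whose valuation ring contains a field. Let $R$ be the strict henselization of this ring, $F$ its fraction field, and $o$ the closed point of $S=\operatorname{Spec}R$. The boundary map is an isomorphism
$$\partial:H^1(F,\mathbb Q_\ell(1))\to H^2_o(S,\mathbb Q_\ell(1))=\mathbb Q_\ell\cdot\operatorname{cl}(o).$$

Let $z,w$ be homologically trivial cycles on $X$ of codimensions $p,q$, supported on disjoint closed sets $Z,W$. We recall Beilinson's local index [Be, §2]. Its definition requires that
$$\operatorname{cl}(z)=0\ \text{ in }H^{2p}(X_F),\qquad \operatorname{cl}(w)=0\ \text{ in }H^{2q}(X_F). \tag{6}$$
We check this in Proposition 5.2.

Choose $g\in H^{2p-1}(X_F\setminus Z)$ whose boundary is $\operatorname{cl}(z)\in H^{2p}_Z(X_F)$. The product $g\cup\operatorname{cl}(w)$ lies in $H^{2d+1}_W(X_F)$, and its trace lies in $H^1(F,\mathbb Q_\ell(1))$. Define $\langle z,w\rangle_v\in\mathbb Q_\ell$ by
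$$\partial\operatorname{Tr}\big(g\cup\operatorname{cl}(w)\big)=\langle z,w\rangle_v\operatorname{cl}(o).$$
By (6), the index does not depend on $g$. It is bilinear and does not depend on the choice of $Z$ and $W$. Under an extension of discrete valuation rings it is multiplied by the ramification index.

We can compute the index on models. Let $\pi:\mathcal X\to S$ be flat and projective of relative dimension $d$, with $\mathcal X$ regular and special fibre $Y$. Let $\psi:\mathcal X_F\to X_F$ be generically finite of constant degree $\delta>0$. Let $Z',W'$ be the closures of $\psi^{-1}Z$ and $\psi^{-1}W$.

An *extension* of $z$ is a class $\xi\in H^{2p}_{Z'\cup Y}(\mathcal X)$ that restricts to $\psi^*\operatorname{cl}(z)$, with supports, on the generic fibre. Call it *flat* if its image in $H^{2p}(\mathcal X)=H^{2p}(Y)$ is zero.

**Lemma 5.1.** *If $z$ has a flat extension $\xi$, then $\operatorname{cl}(z)=0$ in $H^{2p}(X_F)$. If moreover (6) holds, then for every extension $\eta$ of $w$,*
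$$\pi_*(\xi\cup\eta)=\delta\,\langle z,w\rangle_v\operatorname{cl}(o)\quad\text{in }H^2_o(S).$$

*Proof.* By flatness, $\xi=\partial g'$ for some $g'\in H^{2p-1}(\mathcal X_F\setminus Z')$. Then $g=\delta^{-1}\psi_*g'$ has boundary $\operatorname{cl}(z)$. This proves the first assertion.

The supports of $\xi$ and $\eta$ intersect in $Y$, and $\xi\cup\eta=\partial(g'\cup\eta)$ in $H^{2d+2}_Y(\mathcal X)$. Push-forward commutes with $\partial$. By the projection formula, $\pi_*(g'\cup\eta)=\delta\operatorname{Tr}(g\cup\operatorname{cl}(w))$. ∎

In particular, $\langle z,w\rangle_v=0$ if $X$ has a smooth projective model over $R$ in which the closures of $Z$ and $W$ are disjoint. Indeed, the class of the closure of $z$ is then flat, by smooth proper base change.

**Proposition 5.2.** *Condition (6) always holds, and $\langle z,w\rangle_v=\langle w,z\rangle_v\in\Omega$. If $c=0$, this number is rational and independent of $\ell$.*

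*Proof.* Let $R\subset R'$ be an extension of strictly henselian discrete valuation rings, with fraction field $F'$. The absolute Galois group of $F'$ has open image in the quotient $\mathbb Z_\ell(1)$ of that of $F$. The kernel of this quotient has order prime to $\ell$. By Hochschild–Serre and corestriction, $H^*(X_F)\to H^*(X_{F'})$ is injective.

We may therefore enlarge $R$. So assume that $R=\kappa[[t]]$ with $\kappa$ algebraically closed. Treating components separately, assume also that $X_F$ is geometrically connected. By [dJ, Thm. 6.5], after a further finite extension there is a projective strictly semistable $\mathcal X$ with an alteration $\psi:\mathcal X_F\to X_F$.

Represent the refined pull-backs of $z$ and $w$ by cycles on $\psi^{-1}Z$ and $\psi^{-1}W$, and let $\bar z,\bar w$ be their closures. By Theorem C, $\operatorname{cl}(\bar z)+\iota_*u$ is a flat extension of $z$. Likewise $w$ has a flat extension. Lemma 5.1 now gives (6), the symmetry, and the formula
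$$\delta\,\langle z,w\rangle_v=(\bar z\cdot\bar w)+\int_{Y^{(0)}}G^2D_3D_1\big(\iota^*\operatorname{cl}\bar z\big)\cup\iota^*\operatorname{cl}\bar w. \tag{7}$$

The first term is the intersection number of two cycles meeting only in $Y$. It is rational and independent of $\ell$. The second term is a motivated endomorphism of $H^*(\mathrm{point})$, so it lies in $\Omega$ by Lemma 2.1.

If $c=0$, the finitely many varieties and cycles in the second term descend to a field that embeds in $\mathbb C$. The term can then be computed in Betti cohomology with rational coefficients, independently of $\ell$. ∎

### Rational equivalence

The closed set $|w|$ has dimension $p-1$. We use the following consequences of the moving lemma for higher Chow groups of smooth projective varieties [Le, Part I, Ch. II, §3.5].

* Every class in $CH^p(X)$ has a representative disjoint from any given closed set of dimension $p-1$.
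* A rationally trivial cycle $z$ of codimension $p$ disjoint from $|w|$ can be written as $\Gamma(0)-\Gamma(\infty)$. Here $\Gamma$ is a cycle on $X\times\mathbb P^1$ that meets $X\times\{0,\infty\}$ properly and does not meet $|w|\times\{0,\infty\}$.

The next lemma is the reciprocity underlying Bloch's biextension [Bl]; see also [Be, §2].

**Lemma 5.3.** *If $z$ is rationally trivial, there is $f\in K^\times\otimes\mathbb Q$ with $\langle z,w\rangle_v=v(f)$ for all $v$.*

*Proof.* Take $\Gamma$ as above and $W=|w|$. Let $Z$ be the projection to $X$ of $|\Gamma|\cap(X\times\{0,\infty\})$. Let $\tau\in H^1(\mathbb G_m,\mathbb Q_\ell(1))$ be the Kummer class of the coordinate $t$, with its sign chosen so that $\partial\tau=\operatorname{cl}(0)-\operatorname{cl}(\infty)$.

Over $X\setminus Z$, the support of $\Gamma$ is proper and lies in $(X\setminus Z)\times\mathbb G_m$. So we may take $g=\mathrm{pr}_{1*}(\tau\cup\operatorname{cl}\Gamma)$.

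The image of $|\Gamma|\cap(W\times\mathbb P^1)$ in $\mathbb P^1_K$ is closed and avoids $0$ and $\infty$, so it is finite. The refined product $\Gamma\cdot(w\times\mathbb P^1)$ pushes forward to a zero-cycle $\sum n_x[x]$ on this finite set. By the projection formula, $\operatorname{Tr}(g\cup\operatorname{cl}w)$ is, up to a fixed sign, the Kummer class of $\prod_x N_{K(x)/K}(t(x))^{n_x}$. Take $f$ to be this element or its inverse. ∎

### Proof of Theorem A (1)–(3)

Represent $\alpha,\beta$ by cycles $z,w$ with disjoint supports, and set
$$h_B(\alpha,\beta)=\sum_{v\in B^{(1)}}\langle z,w\rangle_v\,[v]\ \in\operatorname{Cl}(B)\otimes\Omega ,$$
where $B^{(1)}$ is the set of points of codimension one. The sum is finite by the remark after Lemma 5.1.

Let $(z',w')$ be another pair of disjoint representatives. Choose a representative $z''$ of $\alpha$ disjoint from both $w$ and $w'$. By Lemma 5.3 and symmetry, the pairs $(z,w)$, $(z'',w)$, $(z'',w')$ and $(z',w')$ give the same divisor class. So $h_B$ is well defined, and it is bilinear.

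Symmetry and (2) follow from Proposition 5.2.

Under a flat dominant morphism $B'\to B$, a point of codimension one maps either to a point of codimension one or to the generic point. In the first case the index is multiplied by the ramification index. In the second case it is zero, by the remark after Lemma 5.1. This proves (1).

For (3), the localization sequence lets us represent $\tilde\alpha$ and $\tilde\beta$ by the closures of $z$ and $w$ plus vertical cycles. Their refined intersection is supported over a proper closed subset of $B$, and so pushes forward to a divisor. By hypothesis, the first cycle gives a flat extension at every $v$. By Lemma 5.1, the coefficient of $[v]$ in this divisor is $\langle z,w\rangle_v$. ∎

## 6. Comparison with the Rössler–Szamuely pairing

We prove Theorem A (4), first for $k$ algebraically closed. We may assume that $X$ is connected.

**Set-up.** Choose an integral projective model $\mathcal X_0\to B$. By [dJ, Thm. 4.1], there is an alteration $\psi:\mathcal X\to\mathcal X_0$, of some degree $\delta$, with $\mathcal X$ smooth over $k$ and $\pi:\mathcal X\to B$ projective.

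Choose a dense open $j:U\to B$ over which $\mathcal X_0$ is smooth, the closures of $Z$ and $W$ are disjoint, and the sheaves $R^i\pi_*\mathbb Q_\ell$ are lisse. Write $\mathcal L^i$ for their restrictions to $U$. Write $\mathcal F^i$ for the corresponding lisse sheaves of $\mathcal X_0$ on $U$. Put $\Sigma=B\setminus U$.

Deleting a closed subset of codimension at least two from $B$ changes neither $\operatorname{Pic}(B)$ nor $H^2(B)$, and both pairings commute with restriction. We may thus assume that $\pi$ is flat and that $\Sigma$ is a smooth divisor. We may also assume that the intermediate extensions of the $\mathcal L^i$ and $\mathcal F^i$ are, up to shift, the sheaves $j_*\mathcal L^i$ and $j_*\mathcal F^i$. The decomposition theorem [BBD, 6.2.5] then gives
$$R\pi_*\mathbb Q_\ell\cong\bigoplus_i j_*\mathcal L^i[-i]\ \oplus\ \mathcal K,\qquad\mathcal K\text{ supported on }\Sigma .$$

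In this situation the definition in [RS, §2] reads as follows. The Abel–Jacobi class of $z$ is an element $\alpha_B$ of the subspace $H^1(B,j_*\mathcal F^{2p-1})\subset H^1(U,\mathcal F^{2p-1})$. Similarly $w$ gives $\beta_B$. Then $h_{RS}(\alpha,\beta)=\alpha_B\cup\beta_B$, formed using the Poincaré pairing
$$j_*\mathcal F^{2p-1}\otimes j_*\mathcal F^{2q-1}\to j_*\mathbb Q_\ell=\mathbb Q_\ell .$$

**Global flat extensions.** Take the closure in $\mathcal X$ of a refined pull-back of $z$. Consider its class with supports in the union of $\pi^{-1}\Sigma$ and the closure of $\psi^{-1}Z$. The $\mathcal K$-component of its image in $H^{2p}(\mathcal X)$ lifts to $H^{2p}_{\pi^{-1}\Sigma}(\mathcal X)$. Subtract this lift, and call the result $\xi$.

The image of $\xi$ in $H^0(B,R^{2p}\pi_*\mathbb Q_\ell)$ is a section of $j_*\mathcal L^{2p}$ that vanishes at the generic point. It is therefore zero. So $\xi$ induces a flat extension of $z$ at each generic point of $\Sigma$. Construct $\eta$ from $w$ in the same way.

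The class $\pi_*(\xi\cup\eta)$ is defined with supports in $\Sigma$. By purity, $H^2_\Sigma(B)$ has the classes of the components of $\Sigma$ as a basis, and Lemma 5.1 computes the coefficients. Hence
$$\pi_*(\xi\cup\eta)=\delta\operatorname{cl}h_B(\alpha,\beta)\quad\text{in }H^2(B). \tag{8}$$

**The Leray spectral sequence.** The classes $\xi$ and $\eta$ lie in the first step of the Leray filtration. They define $\xi_1\in H^1(B,R^{2p-1}\pi_*\mathbb Q_\ell)$ and $\eta_1\in H^1(B,R^{2q-1}\pi_*\mathbb Q_\ell)$. By multiplicativity of the Leray spectral sequence,
$$\pi_*(\xi\cup\eta)=\operatorname{Tr}(\xi_1\cup\eta_1).$$
This is the computation at the end of [RS, §6], whose sign convention we keep. It uses only the trace map and the vanishing of $R^i\pi_*\mathbb Q_\ell$ for $i>2d$, and both are available for our flat $\pi$.

Since $\mathbb Q_\ell=j_*\mathbb Q_\ell$, the sheaf pairing used here factors through $j_*\mathcal L^{2p-1}\otimes j_*\mathcal L^{2q-1}$. The image of $\xi_1$ in $H^1(B,j_*\mathcal L^{2p-1})$ is $\psi^*\alpha_B$: the two classes agree on $U$, and restriction to $U$ is injective on this group. Likewise $\eta_1$ maps to $\psi^*\beta_B$. Finally, $\psi^*$ multiplies the Poincaré pairing by $\delta$. Thus
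$$\pi_*(\xi\cup\eta)=\delta\,h_{RS}(\alpha,\beta).$$
Together with (8), this proves (4) for algebraically closed $k$.

**Algebraic extensions of finite fields.** All data descend to a finite subfield, so assume that $k$ is finite. Both pairings commute with restriction to open subsets. So we may replace $B$ by the smooth locus of a normal compactification $\bar B$.

The complement of $B$ in $\bar B$ then has codimension at least two. Hence $H^1(B_{\bar k},\mathbb Q_\ell(1))=IH^1(\bar B_{\bar k},\mathbb Q_\ell(1))$, which is pure of weight $-1$ [BBD, §5]. By Hochschild–Serre, $H^2(B,\mathbb Q_\ell(1))$ injects into $H^2(B_{\bar k},\mathbb Q_\ell(1))$. The claim follows from the algebraically closed case. ∎

## 7. Proof of Theorem B

Let $k$ be algebraically closed. By Theorem A (4), Beilinson's pairing over $k(t)$ equals $\deg h_{\mathbb P^1}$, so its values lie in $\Omega$. We show conversely that every $\lambda_V(a,b)$ is a rational linear combination of $1$ and such values. The remaining assertions of Theorem B then follow from Theorem A and §2.

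We use a form of Bertini's theorem. Let $T$ be a smooth closed subscheme of pure dimension in a smooth projective variety, with $\dim T<\operatorname{codim}T$. Then a general hypersurface of large degree containing $T$ is smooth. Away from $T$, this holds because the linear system generates 1-jets. Along $T$, the differential of the equation is a general section of a globally generated twist of the conormal bundle. Its rank exceeds $\dim T$, so this section vanishes nowhere.

**Proposition 7.1.** *Let $(A,L)$ be a polarized smooth projective variety of dimension $2s+2$, with $s\ge1$. Let $T_1,T_2,T_1',T_2'$ be pairwise disjoint smooth subvarieties of dimension $s$, with $\operatorname{cl}T_1=\operatorname{cl}T_2=a$ and $\operatorname{cl}T_1'=\operatorname{cl}T_2'=b$. Then a nonzero rational multiple of $\lambda_A(a,b)$ is a value of Beilinson's pairing over $k(t)$.*

*Proof.* We construct a pencil in which one reducible fibre contributes $\lambda_A(a,b)$ and all other fibres contribute zero.

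Replace $L$ by a large multiple of a very ample multiple of itself. This rescales $\lambda_A$ by a nonzero rational number. Let $T$ be the union of the four subvarieties.

*The pencil.* For $i=1,2$, choose a general section $f_i$ of $L$ vanishing on $T_i\cup T_i'$. Its zero locus $Y_i$ is smooth and transversal to the other two subvarieties.

The divisors $Y_1$ and $Y_2$ are transversal. Off $T$ this is Bertini's theorem. At a point of $T\cap Y_1\cap Y_2$, both $df_1$ and $df_2$ are nonzero, and exactly one of them vanishes on the tangent space of $T$.

Choose a general section $f$ of $L^{\otimes2}$ vanishing on $T$. Its zero locus is smooth. Moreover, $C=\{f_1=f_2=f=0\}$ is smooth of dimension $2s-1$. Off $T$ this is again Bertini's theorem. Along $T_i\cup T'_i$, the differential $df$ gives a general section of the twisted conormal bundle modulo $df_i$. That bundle has rank $s+1$, so the section vanishes nowhere. Hence $df_1,df_2,df$ are independent along $T\cap C$.

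Consider the linear system of sections of $L^{\otimes 2}$ vanishing on $T$. Outside $T$, it generates 2-jets at any point and 1-jets at any pair of points. Put $n=2s+2$. The members with each of the following properties form a set of codimension at least 2, by the indicated count.

* A singular point on $T$: $(s+2)-s$.
* A singular point on $(Y_1\cup Y_2)\setminus T$: $(n+1)-(n-1)$.
* A singular point outside $T$ that is not an ordinary double point: $(n+2)-n$.
* Two singular points outside $T$: $2(n+1)-2n$.

A general line through $[f_1f_2]$ meets these sets only at $[f_1f_2]$. So in the pencil
$$X_t=\{f_1f_2=tf\},\qquad t\in\mathbb P^1,$$
every member with $t\ne0$ is either smooth or has a single ordinary double point, which lies outside $Y_1\cup Y_2$. In particular, the total space is regular away from $t=0$.

Let $X$ be the generic member, and consider on it the constant cycles
$$z=T_1-T_2,\qquad w=T_1'-T_2' .$$
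Here $d=2s+1$ and $p=q=s+1$. Both cycles are homologically trivial, since the Gysin map $H^{2s+2}(X_{\bar K})\to H^{2s+4}(A)$ is injective by weak Lefschetz. Their closures $\bar z,\bar w$ are disjoint in any model that maps to $A$.

*The index at $t\neq0$ is zero.* By Lemma 5.1, it suffices to show that $\operatorname{cl}(T_1-T_2)=0$ in $H^{2s+2}(X_t)$. For smooth $X_t$ this is weak Lefschetz.

Otherwise, let $\tilde A$ be the blow-up of $A$ at the double point. The strict transform $\tilde X_t$ is smooth. It is ample in $\tilde A$, because $X_t$ has multiplicity 2 at the point and $L^{\otimes2}$ is at least the third power of a very ample bundle. By weak Lefschetz on $\tilde A$, the class vanishes on $\tilde X_t$.

The exceptional divisor of $\tilde X_t\to X_t$ is a smooth quadric, which has no odd cohomology. Hence $H^{2s+2}(X_t)\to H^{2s+2}(\tilde X_t)$ is injective, and the class vanishes on $X_t$.

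*The index at $t=0$.* Over $k[[t]]$, blow up the ideal $(f_1,t)$ in the total space. The result $\mathcal X$ has local charts
$$\{f_1=ty,\ f=yf_2\}\qquad\text{and}\qquad\{t=y'f_1,\ f_2=y'f\}.$$
It is projective and strictly semistable. Its special fibre has two components: $\tilde Y_1=\mathrm{Bl}_CY_1$, and a copy $\{y'=0\}$ of $Y_2$.

Let $\theta$ be the class of the second component. Then $\theta|_{Y_2}=-L$, and $\theta|_{\tilde Y_1}$ is $L$ minus the class of the exceptional divisor.

The closure of $T_1$ lies in $\{y=0\}$ and misses $Y_2$. The second chart shows that the closure of $T_2$ meets $Y_2$ transversally in $T_2$. The same holds for $T_1'$ and $T_2'$. Hence
$$\operatorname{cl}(\bar z)|_{Y_2}=-\operatorname{cl}(T_2),\qquad \operatorname{cl}(\bar w)|_{Y_2}=-\operatorname{cl}(T_2').$$

Let $x\in H^{2s}(A)$ satisfy $L^2x=a$, and put
$$\xi=\operatorname{cl}(\bar z)-\theta\cup x .$$
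This is an extension of $z$. We claim that it is flat.

On $Y_2$ we have $\operatorname{cl}(T_2)=Lx$, since both sides have Gysin image $a$ and the Gysin map is injective. Thus $\xi|_{Y_2}=0$.

For $\zeta\in H^{2s}(\mathcal X)$, the sum $\int_{\tilde Y_1}\xi\zeta+\int_{Y_2}\xi\zeta$ is the degree of $\xi\zeta$ on the geometric generic fibre, which is zero. So $\int_{\tilde Y_1}\xi\zeta=0$.

Now $H^{2s}(\tilde Y_1)=H^{2s}(Y_1)\oplus H^{2s-2}(C)$. By weak Lefschetz, this space is spanned by classes from $A$ and their products with $\theta$. So $H^{2s}(\mathcal X)\to H^{2s}(\tilde Y_1)$ is surjective, and Poincaré duality gives $\xi|_{\tilde Y_1}=0$. By Lemma 4.1, $\xi$ is flat.

Lemma 5.1 now gives
$$\langle z,w\rangle_0=-\int_{Y_2}x\cup\operatorname{cl}(\bar w)=\int_Ax\cup b=\lambda_A(a,b).$$
Therefore $\deg h_{\mathbb P^1}(z,w)=\lambda_A(a,b)$. ∎

**The general case.** Let $(V,L)$ have dimension $n$, and let $a,b$ be classes of cycles of dimension $s$. By §2 we may assume that these data are defined over $k$. Put $e=n-2s$. If $e=0$ or $s=0$, then $\lambda_V(a,b)$ is rational. Otherwise we use induction on $s$.

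Kleiman's smoothing theorem [Kl, Thm. 5.8] holds in any characteristic. It says that $CH_s(V)_{\mathbb Q}$ is spanned by classes of smooth subvarieties when $s<(n+2)/2$. So we may assume that $a=\operatorname{cl}T$ and $b=\operatorname{cl}T'$ with $T,T'$ smooth.

Polarize $V'=V\times\mathbb P^1$ by $L+h$, where $h$ is the class of a point of $\mathbb P^1$. Solve $(L+h)^{e+1}(x+yh)=ah$ with $x,y\in H^*(V)$. This means
$$L^{e+1}x=0,\qquad (e+1)L^ex+L^{e+1}y=a .$$
In particular $L^{e+2}y=La$. Hence
$$\lambda_V(a,b)=\int_V\big((e+1)x+Ly\big)\cup b=(e+1)\,\lambda_{V'}(ah,bh)+\lambda_V(La,Lb).$$
The last term is covered by induction.

For the first term, place two copies of $T$ and two copies of $T'$ in four distinct fibres of $V'\to\mathbb P^1$. Since $\dim V'\ge2s+2$, Bertini's theorem gives a smooth complete intersection $A\subset V'$ of dimension $2s+2$ containing all four. Its class is $m(L+h)^{e-1}$ for some integer $m>0$.

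The Gysin map to $V'$ is injective on $H^{2s+4}(A)$. So the two copies of $T$ have the same class $a_A$ in $A$, and the two copies of $T'$ have the same class $b_A$. For the same reason, $(L+h)^2(x+yh)|_A=m\,a_A$. Thus
$$\lambda_{V'}(ah,bh)=m\,\lambda_A(a_A,b_A),$$
and Proposition 7.1 completes the proof. ∎
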